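# Uniform asymptotic Chow stability and b-stability of cscK manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,L)$ be a polarized $n$-dimensional manifold with finite automorphism group and a constant scalar curvature Kähler (cscK) metric. We prove that for all large $k$, the Chow weight of every degeneration of $X\subset\mathbb P(H^0(L^k)^*)$, equivariant or not, is at least $\delta/k$ times the normalized $\ell^r$-norm of its centred weights. Here $1\le r<n/(n-1)$, and $\delta>0$ depends neither on $k$ nor on the degeneration. The power of $k$ is optimal, and the estimate fails for $r>n/(n-1)$. A relative version holds for extremal metrics. We also prove that $(X,L)$ is b-stable, the statement towards which Donaldson's paper *b-Stability and blow-ups* was directed.

## 1. Introduction

### 1.1. Definitions

Let $X$ be a connected projective manifold of dimension $n$ and $L$ an ample line bundle. Put $U_k=H^0(X,L^k)$, $N_k=\dim U_k$ and $V=L^n/n!$. For $c\in\mathbb R^N$ write $\|c\|_r=(N^{-1}\sum|c_i|^r)^{1/r}$. Our main hypothesis is:

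**(H)** $c_1(L)$ contains a cscK metric, and $\operatorname{Aut}(X,L)$ is finite modulo scalars.

Let $\mathcal O=\mathbb C\{t\}$, with fraction field $\mathcal M$. Suppose $L^k$ is very ample and put $N=N_k$. A *degeneration of exponent $k$* is given by an $\mathcal O$-lattice $\Lambda\subset U_k\otimes\mathcal M$. A basis $Z_1(t),\dots,Z_N(t)$ of $\Lambda$ embeds $X$ in $\mathbb P^{N-1}$ for small $t\ne0$, and the closure $\mathcal X$ of this family is flat over the disc. These are the arcs of [D3]. By the theory of elementary divisors,
$$\Lambda=\bigoplus_i\mathcal O\,t^{-\lambda_i}e_i(t)\tag{1}$$
for a basis $(e_i(t))$ of $U_k\otimes\mathcal O$ and integers $\lambda_i$, the *weights*. If the $e_i$ are constant, $\mathcal X$ is a *test configuration*. Let $\bar\lambda$ be the mean weight and put $\operatorname{osc}(\mathcal X)=\max\lambda_i-\min\lambda_i$.

Let $G(t)$ be the matrix expressing $(Z_i(t))$ in a fixed basis of $U_k$. Let $R_X\in(\operatorname{Sym}^d\mathbb C^N)^{\otimes(n+1)}$ be the Chow form of $X$ in that basis, where $d=k^nL^n$. Write the order of the pole of $G(t)R_X$ as $(n+1)d\,E(\mathcal X)$. The *Chow weight* is
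$$\operatorname{Ch}(\mathcal X)=E(\mathcal X)-\bar\lambda .$$
Multiplying $\Lambda$ by a power of $t$ changes neither $\operatorname{Ch}$ nor $\lambda-\bar\lambda$. The base change $t\mapsto t^a$ multiplies both by $a$. For test configurations, $\operatorname{Ch}$ and $\operatorname{osc}$ are the quantities $\operatorname{Ch}(W)$ and $N(A)$ of [D4].

Now let $\mathcal X$ have exponent $m$, and let $B$ be a generically reduced component of its central fibre. Donaldson's *descendant* $\mathcal X'_p$ is the degeneration of exponent $mp$ whose lattice consists of the elements of $U_{mp}\otimes\mathcal M$ that are regular at the generic point of $B$, as sections of $\mathcal O_{\mathcal X}(p)$ [D3, §3.1]. We say that $B$ *spans* if it lies in no hyperplane.

Following [D4], $(X,L)$ is *bi-asymptotically stable* if, for all large $\gamma$, all $j\ge j_0(\gamma)$ and all $x\in X$, the sections of $L^{\gamma j}\otimes\mathfrak m_x^j$ give a Chow stable embedding of the blow-up of $X$ at $x$. This follows from (H) [D4, Theorem 1].

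### 1.2. Previous results

* Donaldson [D1] proved that (H) implies Chow stability for large $k$. This gives the sign of $\operatorname{Ch}$. Relative versions for extremal metrics are due to Mabuchi, Seyyedali, Hashimoto and others [M1, Se, H].
* The main theorem of [D4] assumes bi-asymptotic stability. It gives $\operatorname{Ch}(\mathcal X'_p)\ge Kp^{-1}\operatorname{osc}(\mathcal X'_p)$ for infinitely many $p$, with $K>0$ depending on $\mathcal X$. It requires that $\mathcal X$ be equivariant with reduced central fibre, that $B$ span, and that the ordinary and symbolic powers of the ideal of $B$ agree.
* Székelyhidi [Sz1], using a theorem of Boucksom, strengthened this. Under (H), each fixed filtration of positive norm has positive asymptotic Chow weight. The bound depends on the filtration. As he notes, b-stability allows more general families of degenerations than those he encodes by filtrations.
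* Mabuchi [M2] considered arbitrary sequences of test configurations of growing exponent, normalized by $k^{-1}\|\lambda-\bar\lambda\|_1$. He proved *semi*stability in this sense for cscK manifolds.
* (H) implies uniform K-stability [BDL], also with respect to arcs [DR]. Existence was characterized by stronger stability notions in [BJ, DZ], and then by uniform K-stability itself by Trusiani [Tr]. Uniform K-stability concerns the Donaldson–Futaki invariant, the limit of the Chow weights of a *fixed* degeneration under re-embedding. It says nothing directly about the Chow weight at the degeneration's own exponent.

### 1.3. New results

**Theorem A.** *Assume (H) and let $1\le r<n/(n-1)$. There are $\delta>0$ and $k_0$, depending only on $(X,L,r)$, such that every degeneration of every exponent $k\ge k_0$ satisfies*
$$\operatorname{Ch}(\mathcal X)\ \ge\ \frac{\delta}{k}\,\|\lambda-\bar\lambda\|_r .\tag{2}$$

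For $n=1$ we read $n/(n-1)=\infty$. Inequality (2) implies asymptotic Chow stability, uniform K-stability, and Székelyhidi's positivity of asymptotic Chow weights with a constant independent of the filtration. In §2 we show that the factor $1/k$ is optimal and that (2) fails for $r>n/(n-1)$. We do not settle the endpoint $r=n/(n-1)$.

To allow automorphisms, let $\mathbb T\subset\operatorname{Aut}(X,L)$ be a maximal compact torus; it contains the unit scalars. Call a test configuration *orthogonal to $\mathbb T$* if the $e_i$ in (1) are $\mathbb T$-eigenvectors whose weights $w_i\in\operatorname{Lie}(\mathbb T)^*$ satisfy $\sum\lambda_iw_i=0$. This forces $\bar\lambda=0$.

**Theorem A′.** *If $c_1(L)$ contains an extremal metric, the conclusion of Theorem A holds for all test configurations orthogonal to $\mathbb T$.*

**Theorem B.** *Let $L^m$ be very ample. Let $\mathcal X$ be any degeneration of exponent $m$ and $B$ a generically reduced component of its central fibre. Consider the inequality*
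$$\operatorname{Ch}(\mathcal X'_p)\ \ge\ \frac{K}{mp}\operatorname{osc}(\mathcal X'_p).\tag{3}$$

1. *Under (H), (3) holds for all sufficiently large $p$, with $K>0$ depending only on $(X,L)$.*
2. *Under (H), if $B$ spans, (3) holds for all $p\ge k_0/m$, with $K>0$ depending only on $(X,L,m)$.*
3. *If $(X,L)$ is only assumed bi-asymptotically stable and $B$ spans, (3) holds for an infinite set of $p$. This set and $K>0$ depend only on $(X,L,m)$.*
4. *Under either hypothesis, $(X,L)$ is b-stable in the sense of [D3].*

Part 3 contains the main theorem of [D4], with the same stability hypothesis. It removes equivariance, reducedness of the central fibre and the condition on symbolic powers. Its constant is uniform in $\mathcal X$, which is what part 4 needs.

**Corollary C.** *(H) holds if and only if there are $\delta>0$ and $k_0$ such that (2) holds with $r=1$ for all test configurations of exponent $k\ge k_0$.*

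The "if" direction uses the preprint [Tr]. Nothing else in this paper depends on it.

**Method.** As in [D2], we bound the Chow weight below by the moment map at one embedding. For each test configuration we choose an embedding that is deliberately unbalanced, by an amount $\delta/k$, in the direction dual to $\lambda$. The required Kähler potential may oscillate at the scale $k^{-1/2}$, where the usual Bergman expansion fails. We prove a substitute (Proposition 3), in which the linearized scalar curvature is averaged against a kernel with nowhere vanishing Fourier transform. This averaging can be approximately inverted, and Schauder's fixed point theorem then produces the potential.

## 2. Chow weights

We use two standard facts about a test configuration with basis $(e_i)$ and weights $\lambda_i$.

**(F1)** [Mu, Proposition 2.11]. For large $l$, filter $U_{kl}$ by the spans of the degree $l$ monomials in the $e_i$ of weight at least $a$, for $a\in\mathbb Z$. The sum of the weights of this filtration is $E(\mathcal X)\,Vk^n\,l^{n+1}+O(l^n)$.

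**(F2)** [Z, PS, D2]; see also [D3, §2.2]. Embed $X$ by the $e_i$ and put $H=\sum\lambda_i|e_i|^2/\sum|e_i|^2$. Then
$$E(\mathcal X)\ge\int_XH\,\omega_{FS}^n\Big/\int_X\omega_{FS}^n.$$

The next observation is contained in the proof of [D3, Lemma 1].

**Lemma 1.** *Let $\mathcal X$ be given by (1). Let $\mathcal X^0$ be the test configuration with basis $(e_i(0))$ and the same weights. Then $\operatorname{Ch}(\mathcal X)\ge\operatorname{Ch}(\mathcal X^0)$.*

*Proof.* In the basis $(e_i(0))$ we have $G(t)=t^{-\lambda}G_0(t)$, with $G_0$ holomorphic and $G_0(0)=I$. Decompose $G_0(t)R_X$ into weight vectors for $t^{-\lambda}$. If a component of $R_X$ is nonzero, the same component of $G_0(t)R_X$ is nonzero at $t=0$. So the pole order of $G(t)R_X$ is at least that of $t^{-\lambda}R_X$. ∎

Under (H), $\mathbb T$ consists of scalars. By Lemma 1, and after replacing $\lambda$ by $N(\lambda-\bar\lambda)$, Theorem A follows from Theorem A′.

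**Sharpness.** Take a test configuration with $\lambda=(0,\dots,0,-1)$. Then $E\le0$, so $\operatorname{Ch}\le1/N$, while $\|\lambda-\bar\lambda\|_r\ge\frac12N^{-1/r}$. Since $N\sim Vk^n$, inequality (2) forces $r\le n/(n-1)$.

Next fix an ample test configuration and embed it with exponent $k$, for $k$ large and divisible. Then $\operatorname{Ch}$ converges to a fixed positive multiple of its Donaldson–Futaki invariant, and $k^{-1}\|\lambda-\bar\lambda\|_r$ converges to its $L^r$-norm [BHJ]. So $1/k$ cannot be replaced by a factor that decays more slowly.

**Proof of Corollary C, given Theorem A.** Suppose (2) holds with $r=1$. Then the Chow point is stable, so its stabilizer is finite and $\operatorname{Aut}(X,L)$ is finite modulo scalars. The limit just described bounds the Donaldson–Futaki invariant below by a fixed positive multiple of the $L^1$-norm. That norm dominates a fixed positive multiple of $J^{\rm NA}$ [BHJ, Theorem 7.9], so $(X,L)$ is uniformly K-stable. By [Tr, Theorem A], uniform K-stability and finiteness of the automorphism group imply the existence of a cscK metric. ∎

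## 3. Averaging at the scale $k^{-1/2}$

In §§3–5 we fix $q\in(n,\infty)$ and a Hermitian metric $h$ on $L$ with Kähler curvature form $\omega=i\,g_{a\bar b}\,dz_a\wedge d\bar z_b\in2\pi c_1(L)$. Constants $C$ depend only on these data. The symbol $o(1)$ refers to $k\to\infty$ and is uniform in the points, potentials and test configurations considered. We always take $k$ large.

Write $\Delta=g^{a\bar b}\partial_a\partial_{\bar b}$, $R_{a\bar b}=-\partial_a\partial_{\bar b}\log\det g$, $S=g^{a\bar b}R_{a\bar b}$, and
$$P\phi=\Delta^2\phi+R^{a\bar b}\phi_{a\bar b}.$$
The measure $\mu=\omega^n/((2\pi)^nn!)$ has mass $V$. On $\mathbb C^n$, the symbol $d\zeta$ denotes $\pi^{-n}$ times Lebesgue measure, and $D_k=\{|\zeta|\le\log k\}$.

For $x\in X$ choose a normal holomorphic chart $\tau_x:\{|z|<2R\}\to X$ centred at $x$, and a holomorphic frame of $L$, in which
$$h=e^{-|z|^2-\Theta_x(z)},\qquad\Theta_x=O(|z|^4).$$
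Distances are normalized so that $\operatorname{dist}(x,\tau_x(z))\sim|z|$ as $z\to0$.

These choices can be made smoothly in $x$ locally. Partition $X$ into finitely many Borel pieces, each relatively compact in an open set carrying such a smooth choice. If $R$ is small and $|z|\le R$, the map $x\mapsto\tau_x(z)$ is injective on each piece, with Jacobian close to $1$. Hence
$$\|f(\tau_x(z))\|_{L^p_x}\le C\|f\|_{L^p}\qquad(|z|\le R,\ 1\le p\le\infty).\tag{4}$$

For a radial function $\beta(\zeta)=\beta(|\zeta|)$ in $L^1(\mathbb C^n)$, define
$$[\beta]_kf(x)=k^n\!\int_X\beta\big(\sqrt k\operatorname{dist}(x,y)\big)f(y)\,d\mu(y),$$
$$[\beta]'_kf(x)=\int_{D_k}\beta(\zeta)\,f\big(\tau_x(\zeta/\sqrt k)\big)\,d\zeta .$$

**Lemma 2.** *The following hold for these operators on $L^q(X)$. The rates of convergence may depend on the radial functions, but $C$ does not.*

(a) *Both operators have norm at most $C\|\beta\|_{L^1}$.*

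(b) *The operators $[\beta]_k-[\beta]'_k$ and $[\beta_1]_k[\beta_2]_k-[\beta_1*\beta_2]_k$ tend to $0$ in norm.*

(c) *If $\int\beta\,d\zeta=1$ and $f\in C^1(X)$, then*
$$\|[\beta]_kf-f\|_{L^q}\le Ck^{-1/2}\Big(\int|\zeta||\beta|\,d\zeta\Big)\|df\|_{L^q}+o(1)\|f\|_{L^q}.$$

*Proof.* (a) For $[\beta]'_k$, use (4) and Minkowski's inequality. The kernel of $[\beta]_k$ is symmetric. Its absolute integral in $y$ is at most $C\|\beta\|_{L^1}$, because the exponential map has bounded Jacobian on the ball of radius $\operatorname{diam}X$. Schur's test applies.

(b) By (a) and density, we may take the radial functions continuous with compact support. The rescaled metrics $k\omega$ converge to the Euclidean metric on bounded sets in the coordinates $\zeta=\sqrt k\,z$, uniformly in $x$. So each difference has a kernel that is uniformly $o(k^n)$ and is supported where $\operatorname{dist}(x,y)=O(k^{-1/2})$. Apply Schur's test again.

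(c) By (b), we may replace $[\beta]_k$ by $[\beta]'_k$. Integrating along a segment and using (4) gives $\|f(\tau_x(z))-f(x)\|_{L^q_x}\le C|z|\,\|df\|_{L^q}$. Conclude by Minkowski's inequality and $\int_{D_k}\beta\,d\zeta\to1$. ∎

For a positive Hermitian matrix $A$ put $A(\zeta)=\sum A_{a\bar b}\zeta_a\bar\zeta_b$ and
$$d\gamma_A=e^{-A(\zeta)}\det A\,d\zeta,\qquad\kappa_A(\zeta)=2\det A\int_0^1t^{1-n}e^{-A(\zeta)/t}\,dt .$$
Both $\gamma_A$ and $\kappa_A\,d\zeta$ are probability measures. Put $\kappa=\kappa_I$ and $M_k=[\kappa]_k$. The Fourier transform
$$\hat\kappa(\xi)=2\int_0^1t\,e^{-t|\xi|^2/4}\,dt$$
is smooth and strictly positive.

Given $\vartheta>0$, choose a real radial Schwartz function $\beta$ with $\hat\beta$ compactly supported, $\int\beta\,d\zeta=1$ and $\int|\zeta||\beta|\,d\zeta\le\vartheta$. The last condition is arranged by rescaling. Define a real radial Schwartz function $\nu$ by $\hat\nu=\hat\beta/\hat\kappa$, and put $Q_k=[\nu]_k$. Since $\kappa*\nu=\beta$, Lemma 2 gives
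$$\|Q_k\|\le C_\vartheta,\qquad\|M_kQ_kf-f\|_{L^q}\le C\vartheta\,k^{-1/2}\|df\|_{L^q}+o(1)\|f\|_{L^q}.\tag{5}$$
Here $C$ is independent of $\vartheta$. The operator $Q_k$ commutes with isometries.

## 4. The Bergman function of a Sobolev potential

Since $q>n$ and $\dim_{\mathbb R}X=2n$, we have embeddings
$$W^{4,q}\subset C^{2,\alpha}\ \text{ for some }\alpha\in(0,1),\qquad W^{4,q}\subset W^{3,2q}.\tag{6}$$
Fix $\varepsilon_0\in(0,1]$ such that $\|\phi\|_{W^{4,q}}\le\varepsilon_0$ implies $\frac12\omega\le\omega_\phi:=\omega+i\partial\bar\partial\phi\le2\omega$. Call such real functions $\phi$ *small*.

For small $\phi$, let $\mu_\phi=\omega_\phi^n/((2\pi)^nn!)$. We measure sections of $L^k$ pointwise by $h^ke^{-k\phi}$, and in $L^2$ using $\mu_\phi$. For an orthonormal basis $(s_i)$ of $U_k$ put $\rho=k^{-n}\sum|s_i|^2$.

For a fixed smooth potential, $2k(\rho-1)$ converges to the scalar curvature of $\omega_\phi$ [Lu]. The following estimate is uniform over all small potentials. Its proof starts from the peak section method of [Ti].

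**Proposition 3.** *For small $\phi$, we have $\sup_X|\rho-1|=o(1)$ and*
$$\big\|2k(\rho-1)-S+M_kP\phi\big\|_{L^q}\le C\|\phi\|_{W^{4,q}}^2+o(1).$$

*Proof.* For fixed $k$ all terms are continuous in $\phi\in W^{4,q}$, so we may assume $\phi$ smooth. Put $\varepsilon=\|\phi\|_{W^{4,q}}$. Write $\equiv$ for equality up to a function of $x$ with $L^q$-norm at most $C\varepsilon^2+o(1)$.

*Step 1: the local model.* Let $\phi_x=\phi\circ\tau_x$, and let $J_x$ be its Taylor polynomial of degree two at $0$. Put $A=I+((\phi_x)_{a\bar b}(0))$, so that $\frac12I\le A\le2I$. Let $\Xi_x$ be $\Theta_x+\phi_x-J_x$ multiplied by a fixed cut-off function, equal to $1$ near $0$ and supported in $|z|<R$. Put
$$\psi(\zeta)=k\,\Xi_x(\zeta/\sqrt k).$$

Absorb the pluriharmonic part of $kJ_x$ into the frame of $L^k$. In the coordinates $\zeta\in D_k$ the metric on $L^k$ becomes $e^{-A(\zeta)-\psi(\zeta)}$. If a section $s$ is represented by $f(\zeta)$, then $|s|^2(x)=|f(0)|^2$ and
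$$k^n|s|^2d\mu_\phi=|f|^2(1+u)\,d\gamma_A,\qquad1+u=e^{-\psi}\det\big(I+A^{-1}(\psi_{a\bar b})\big).\tag{7}$$

Let $\Pi=|\psi|+|\nabla^2\psi|$. By (6), $\Pi\le Ck^{-\alpha/2}(\log k)^{3}=o(1)$ on $D_k$. With $\Delta_A=A^{a\bar b}\partial_a\partial_{\bar b}$, it follows that
$$u=-\psi+\Delta_A\psi+O(\Pi^2)=o(1)\quad\text{on }D_k.\tag{8}$$

*Step 2: two-sided bounds.* We have $\rho(x)=\sup_s|f(0)|^2/(k^n\|s\|_{L^2}^2)$. We claim that
$$\Big(\int_{D_k}(1+u)\,d\gamma_A\Big)^{-1}-Ck^{-2}\ \le\ \rho(x)\ \le\ \int_{D_k}\frac{d\gamma_A}{1+u}+Ck^{-2}.\tag{9}$$
Note that the $\gamma_A$-mass outside $\frac12D_k$ is $O(k^{-\infty})$.

For holomorphic $f$, circle invariance gives $\gamma_A(D_k)f(0)=\int_{D_k}f\,d\gamma_A$. The Cauchy–Schwarz inequality and (7) give the upper bound.

For the lower bound, let $s^0$ be the smooth section represented by a cut-off function with values in $[0,1]$, with bounded gradient, equal to $1$ on $\frac12D_k$ and supported in $D_k$. Then $\|\bar\partial s^0\|_{L^2}=O(k^{-\infty})$. We have $k\omega_\phi+\operatorname{Ric}\omega\ge k\omega/4$, and $\mu_\phi$ is uniformly comparable to $\mu$. So Hörmander's estimate gives $s^1$ with $\bar\partial s^1=\bar\partial s^0$ and $\|s^1\|_{L^2}=O(k^{-\infty})$. As $s^1$ is holomorphic on $|\zeta|<1$, its value at $x$ is also $O(k^{-\infty})$. Testing with $s^0-s^1$ proves (9).

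From (8) and (9) we obtain $\rho=1+o(1)$ uniformly, and
$$\rho(x)=1+\int_{D_k}(\psi-\Delta_A\psi)\,d\gamma_A+O\Big(k^{-2}+\int_{D_k}\Pi^2e^{-|\zeta|^2/2}d\zeta\Big).\tag{10}$$

*Step 3: the quadratic error.* For $\zeta\in D_k$, Taylor's formula gives
$$\Pi(\zeta)\le C(1+|\zeta|)^4\Big(k^{-1}+k^{-1/2}\int_0^1|\nabla^3\phi_x|(t\zeta/\sqrt k)\,dt\Big).$$
By (4) and (6), $\|\Pi(\zeta)\|_{L^{2q}_x}\le C(1+|\zeta|)^4(k^{-1}+\varepsilon k^{-1/2})$. By Minkowski's inequality, the error in (10) therefore has $L^q$-norm at most $C(k^{-2}+\varepsilon^2/k)$.

Also $\Pi\le Ck$ on all of $\mathbb C^n$. So the main integral in (10) can be extended to $\mathbb C^n$ at a cost $O(k^{-\infty})$.

*Step 4: the linear term.* Let $\Gamma(t)=\int\psi(\sqrt t\,\zeta)\,d\gamma_A$. The heat equation gives $\Gamma^{(j)}(t)=\int(\Delta_A^j\psi)(\sqrt t\,\zeta)\,d\gamma_A$. Since $\Gamma(0)=0$,
$$\int(\psi-\Delta_A\psi)\,d\gamma_A=\Gamma(1)-\Gamma'(1)=-\int_0^1t\,\Gamma''(t)\,dt .$$
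Consequently
$$2k(\rho-1)\equiv-\int_{\mathbb C^n}(\Delta_A^2\Xi_x)(\zeta/\sqrt k)\,\kappa_A(\zeta)\,d\zeta.\tag{11}$$

Comparing the Gaussians for each $t$ gives
$$\kappa_A\le C\kappa_{I/4},\qquad|\kappa_A-\kappa|\le C\varepsilon\,\kappa_{I/4}.\tag{12}$$
Put $Y=\sum_{j\le4}|\nabla^j\phi|$, so that $\|Y\|_{L^q}\le C\varepsilon$. On the support of $\Xi_x$ we have $|\nabla^4\Xi_x|\le C(1+Y\circ\tau_x)$. By (4) and (12), the part of (11) outside $D_k$ is $o(1)$ in $L^q$.

Now let $z\in k^{-1/2}D_k$, where $\Delta_A^2\Xi_x=\Delta_A^2\Theta_x+\Delta_A^2\phi_x$. Put $c(x)=(R^{a\bar b}\phi_{a\bar b})(x)$. We use
$$R_{a\bar b}(x)=-\sum_e(\Theta_x)_{a\bar be\bar e}(0),$$
$$A^{a\bar b}=\delta_{ab}-(\phi_x)_{b\bar a}(0)+O(\varepsilon^2),\qquad g^{a\bar b}=\delta_{ab}-(\Theta_x)_{b\bar a}+O(|z|^4).$$
These formulas and the $C^{2,\alpha}$ bound on $\phi$ give
$$\begin{aligned}
\Delta_A^2\Theta_x(z)&=-S(x)+2c(x)+O(\varepsilon^2+|z|),\\
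\Delta_A^2\phi_x(z)&=\Delta_I^2\phi_x(z)+O\big(\varepsilon\,Y(\tau_x(z))\big),\\
(P\phi)(\tau_x(z))&=\Delta_I^2\phi_x(z)+2c(x)+O\big(|z|^\alpha+|z|\,Y(\tau_x(z))\big).
\end{aligned}$$
In the last line, one copy of $c(x)$ is the Ricci term of $P$. The other arises when both outer derivatives in $\Delta^2\phi$ fall on $g^{a\bar b}$. Thus
$$\Delta_A^2\Xi_x(z)=-S(x)+(P\phi)(\tau_x(z))+O\big(\varepsilon^2+|z|^\alpha+(\varepsilon+|z|)\,Y(\tau_x(z))\big).$$

Insert this in (11). By (4), (12) and $\int_{D_k}\kappa_A\,d\zeta=1+o(1)$,
$$2k(\rho-1)\equiv S(x)-\int_{D_k}(P\phi)\big(\tau_x(\zeta/\sqrt k)\big)\,\kappa_A(\zeta)\,d\zeta .$$
Replacing $\kappa_A$ by $\kappa$ costs at most $C\varepsilon\|P\phi\|_{L^q}\le C\varepsilon^2$. The integral then equals $[\kappa]'_kP\phi$, and Lemma 2(b) finishes the proof. ∎

## 5. Proof of Theorems A and A′

Since $\|\cdot\|_1\le\|\cdot\|_r$, we may assume $1<r<n/(n-1)$. Let $q\in(n,\infty)$ be the conjugate exponent.

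### 5.1. A lower bound for the Chow weight

Let $\phi$ be small, $(s_i)$ an orthonormal basis, and $\nabla$ the Chern connection of $h^ke^{-k\phi}$. Put
$$a_i=k^{-n}\big(|s_i|^2+k^{-1}|\nabla s_i|^2\big).$$

**Lemma 4.** *We have $\sum a_i\le C$. Moreover, $\big\|\sum|c_i|a_i\big\|_{L^p}\le C\|c\|_p$ for all $c\in\mathbb R^N$ and $1\le p<\infty$.*

*Proof.* In the frame used in (7), the weight vanishes to second order at $0$. So for every $s\in U_k$, Cauchy's estimates give
$$(|s|^2+k^{-1}|\nabla s|^2)(x)=|f(0)|^2+|\partial f(0)|^2\le Ck^n\int_{\operatorname{dist}(x,\cdot)<2/\sqrt k}|s|^2d\mu_\phi .$$
Thus each of the $n+1$ functionals $f(0)$, $\partial_af(0)$ has squared norm at most $Ck^n$. This gives $\sum a_i\le C$.

Integrating the same estimate in $x$ gives $\int a_i\,d\mu\le Ck^{-n}\le C/N$. By Hölder's inequality, $(\sum|c_i|a_i)^p\le C^{p-1}\sum|c_i|^pa_i$. Integrating this proves the lemma. ∎

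**Lemma 5.** *Let $\mathcal X$ be the test configuration with basis $(s_i)$ and weights $\lambda_i$, where $\bar\lambda=0$. Let $\sigma_i\in[-\frac12,\frac12]$ and put $F=k^{-n}\sum(1+\sigma_i)|s_i|^2$. Then*
$$V\operatorname{Ch}(\mathcal X)\ge k^{-n}\sum\sigma_i\lambda_i-C\,\|F-1\|_{L^q}\|\lambda\|_r .$$

*Proof.* By Proposition 3, $\frac14\le F\le2$. Embed $X$ by $Z_i=k^{-n/2}(1+\sigma_i)^{1/2}s_i$. This rescaling does not change the lattice. Put
$$\omega'=k^{-1}\omega_{FS}=\omega_\phi+k^{-1}i\partial\bar\partial\log F,\qquad H=\frac{\sum\lambda_i|Z_i|^2}{\sum|Z_i|^2},$$
and let $\mu'=\omega'^n/((2\pi)^nn!)$. By (F2), $V\operatorname{Ch}(\mathcal X)\ge\int H\,d\mu'$.

Work in the coordinates and frame of (7) at $x$. The $Z_i$ are holomorphic, so $\partial\bar\partial\log\sum|Z_i|^2$ and $\partial\bar\partial H$ involve only their values and first derivatives. At $\zeta=0$ we have $|Z_i|^2+|\partial Z_i|^2\le2a_i$ and $\sum|Z_i|^2\ge\frac14$. Therefore
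$$0<\omega'\le C\omega,\qquad|H|+k^{-1}|i\partial\bar\partial H|_\omega\le C\sum|\lambda_i|a_i .$$
By Lemma 4, the last expression has $L^r$-norm at most $C\|\lambda\|_r$.

Integration by parts is valid for $C^2$ potentials by approximation, and gives
$$\int H(\omega'^n-\omega_\phi^n)=\int\log F\cdot k^{-1}i\partial\bar\partial H\wedge\sum_{j=0}^{n-1}\omega'^j\wedge\omega_\phi^{n-1-j}.$$
By Hölder's inequality, both this integral and $\int H(F-1)\,d\mu_\phi$ are bounded in absolute value by $C\|F-1\|_{L^q}\|\lambda\|_r$. Finally,
$$\int HF\,d\mu_\phi=k^{-n}\sum\lambda_i(1+\sigma_i)=k^{-n}\sum\sigma_i\lambda_i .\qquad∎$$

### 5.2. The extremal metric

Now take $\omega$ extremal. By Calabi's theorem we may assume that $\omega$ and $h$ are $\mathbb T$-invariant. We recall some standard facts; see [Sz2].

The Lie algebra of $\mathbb T$ is identified with the space $\mathcal P$ of invariant real functions $\theta$ for which $v_\theta=g^{a\bar b}\theta_{\bar b}\partial_a$ is holomorphic. This uses the maximality of $\mathbb T$. Extremality means $S\in\mathcal P$. On invariant real functions, the Lichnerowicz operator is
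$$\mathbb L\phi=P\phi+v_S(\phi).$$
It is real, elliptic and self-adjoint, with kernel $\mathcal P$. So for each invariant $f\in L^q$ there is a unique pair $(\phi,\theta)$, with $\phi\in W^{4,q}$ invariant and orthogonal to $\mathcal P$, and $\theta\in\mathcal P$, such that
$$\mathbb L\phi+\theta=f,\qquad\|\phi\|_{W^{4,q}}+\|\theta\|_{C^1}\le C\|f\|_{L^q}.\tag{13}$$
Under (H), $\mathcal P=\mathbb R$ and all the $v_\theta$ vanish.

Up to a constant factor, $\theta$ acts on $U_k$ by $\theta+k^{-1}\nabla^h_{v_\theta}$, where $\nabla^h$ is the Chern connection of $h^k$. Let $w_i(\theta)$ be the eigenvalue of this operator on a $\mathbb T$-eigenvector $s_i$. Evaluating at a maximum of $|s_i|_{h^k}$ shows that $|w_i(\theta)|\le\sup|\theta|$.

For small invariant $\phi$, the same operator equals $\theta+v_\theta(\phi)+k^{-1}\nabla_{v_\theta}$. Suppose $(s_i)$ is an orthonormal basis of eigenvectors. Then Lemma 4 and Proposition 3 give
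$$k^{-n}\sum w_i(\theta)|s_i|^2=(\theta+v_\theta(\phi))\rho+O(k^{-1/2})=\theta+v_\theta(\phi)+o(1),\tag{14}$$
uniformly on $X$ and for $\theta$ in bounded subsets of $\mathcal P$.

### 5.3. The fixed point

Let $\mathcal X$ be orthogonal to $\mathbb T$, with basis $(e_i)$ and weights $\lambda_1\ge\dots\ge\lambda_N$, not all zero. Choose $\eta\in\mathbb R^N$ with
$$\|\eta\|_q=1,\qquad N^{-1}\sum\eta_i\lambda_i=\|\lambda\|_r .$$

Let $\mathcal K$ be the set of small invariant potentials. It is convex. It is compact in $C^2(X)$, by (6) and the weak compactness of balls in $W^{4,q}$.

For $\phi\in\mathcal K$, apply the Gram–Schmidt process to $e_1,\dots,e_N$ to obtain an orthonormal basis $s_i(\phi)$. It depends continuously on $\phi\in C^2$. Distinct $\mathbb T$-weight spaces are orthogonal, so $s_i(\phi)$ has the same $\mathbb T$-weight as $e_i$. Since the $\lambda_i$ are non-increasing, the sections $t^{-\lambda_i}s_i(\phi)$ generate the lattice of $\mathcal X$. Put
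$$b(\phi)=k^{-n}\sum\eta_i|s_i(\phi)|^2 .$$
This function is invariant, and Lemma 4 gives
$$\|b(\phi)\|_{L^q}+k^{-1/2}\|d\,b(\phi)\|_{L^q}\le C.\tag{15}$$

Let $\vartheta,\delta>0$, to be fixed below. Send $\phi\in\mathcal K$ to the potential solving (13) with $f=\delta Q_kb(\phi)$. This map is continuous in the $C^2$ topology. By (5) and (15), its values have $W^{4,q}$-norm at most $C_\vartheta\delta$. If $C_\vartheta\delta\le\varepsilon_0$, Schauder's theorem gives a fixed point. We obtain $\phi\in\mathcal K$ and $\theta\in\mathcal P$ such that, with $b=b(\phi)$,
$$\mathbb L\phi+\theta=\delta Q_kb,\qquad\|\phi\|_{W^{4,q}}+\|\theta\|_{C^1}\le C_\vartheta\delta .\tag{16}$$

Apply Lemma 5 to the basis $s_i(\phi)$, with
$$\sigma_i=\frac{\delta\eta_i-w_i(S+\theta)}{2k}.$$
We have $|\eta_i|\le N^{1/q}=O(k^{n/q})$ and $q>n$, so $\max|\sigma_i|=o(1)$. Orthogonality to $\mathbb T$ gives
$$k^{-n}\sum\sigma_i\lambda_i=\frac{\delta\,(V+o(1))}{2k}\,\|\lambda\|_r .\tag{17}$$

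Now write $\equiv$ for equality up to an error of $L^q$-norm at most $C_\vartheta\delta^2+o(1)$. Then $v_\theta(\phi)\equiv0$. Using in turn (14), Proposition 3, Lemma 2(c) and (16), we find
$$\begin{aligned}
2k(F-1)&\equiv2k(\rho-1)+\delta b-S-\theta-v_S(\phi)\\
&\equiv\delta b-M_kP\phi-\theta-v_S(\phi)\\
&\equiv\delta b-M_k(\mathbb L\phi+\theta)\\
&=\delta\,(b-M_kQ_kb).
\end{aligned}$$
By (5) and (15), $2k\|F-1\|_{L^q}\le C\vartheta\delta+C_\vartheta\delta^2+o(1)$. Lemma 5 and (17) now give
$$2kV\operatorname{Ch}(\mathcal X)\ge\big(V\delta-C\vartheta\delta-C_\vartheta\delta^2-o(1)\big)\|\lambda\|_r,$$
where $C$ is independent of $\vartheta$.

First choose $\vartheta$, then $\delta$, and then $k_0$, so that each of the three error terms is at most $V\delta/6$ for $k\ge k_0$. None of these choices depends on $\mathcal X$. We obtain $\operatorname{Ch}(\mathcal X)\ge\frac{\delta}{4k}\|\lambda\|_r$. This proves Theorem A′, and hence Theorem A. ∎

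## 6. The weights of descendants

To pass from (2) to (3), we compare $\|\lambda-\bar\lambda\|_1$ with the oscillation, uniformly in the degeneration. No stability hypothesis is needed for this comparison.

Let $\mathcal X$ and $B$ be as in Theorem B, and regard $\mathcal X$ as a scheme over $\mathcal O$. Its local ring at the generic point of $B$ is a discrete valuation ring $\mathcal O_v$ with uniformizer $t$. The valuation $v$ is defined on the function field of $X_{\mathcal O}=X\times\operatorname{Spec}\mathcal O$. By properness it has a centre on $X_{\mathcal O}$, which lies in the special fibre $X$.

Choose a closed point $x$ in the closure of this centre. Then $v\ge0$ on the local ring $\mathcal A$ of $X_{\mathcal O}$ at $x$. Choose $s_0\in U_m$ with $s_0(x)\ne0$. Multiply the lattice $\Lambda$ of $\mathcal X$ by a power of $t$ so that a basis $(Z_i)$ satisfies $\min_iv(Z_i/s_0)=0$. The lattice of $\mathcal X'_p$ is then
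$$\Lambda'_p=\{s\in U_{mp}\otimes\mathcal M:\ v(s/s_0^p)\ge0\}.$$
Let $T$ be the largest weight of $\Lambda$ in this normalization. Then $t^TZ_i/s_0\in\mathcal A$, and so $T\ge0$.

Write a nonzero $s\in U_{mp}\otimes\mathcal M$ as $t^a\tilde s$, with $\tilde s\in U_{mp}\otimes\mathcal O$ and $\tilde s(0)\ne0$. Put $\chi(s)=v(\tilde s/s_0^p)$. Then $\chi(ss')=\chi(s)+\chi(s')$ and $\chi(s_0)=0$. The next lemma is an inequality of Izumi type with an explicit constant.

**Lemma 6.** $\ 0\le\chi(s)\le T\operatorname{ord}_x\tilde s(0)$.

*Proof.* The lower bound holds because $\tilde s/s_0^p\in\mathcal A$.

Let $\partial_1,\dots,\partial_n$ be the derivations dual to algebraic local coordinates at $x$, extended $\mathcal O$-linearly. They preserve $\mathcal A$. Hence $t^T\partial_a$ maps each $Z_i/s_0$ into $\mathcal A\subset\mathcal O_v$.

Every element of $\mathcal O_v$ is a quotient of two polynomials over $\mathcal O$ in the $Z_i/s_0$, with denominator a unit of $\mathcal O_v$. So $t^T\partial_a$ preserves $\mathcal O_v$. Since $\partial_at=0$ and $t$ is a uniformizer, it follows that
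$$v(\partial_af)\ge v(f)-T$$
for every rational function $f$.

Take $f=\tilde s/s_0^p$. Some derivative $\partial^\alpha f$ with $|\alpha|=\operatorname{ord}_x\tilde s(0)$ is a unit of $\mathcal A$. Then $0=v(\partial^\alpha f)\ge v(f)-T|\alpha|$. ∎

Intersecting with very ample divisors through $x$ shows that $\operatorname{ord}_xs\le C_0k$ for all nonzero $s\in U_k$, where $C_0$ depends only on $(X,L)$. So $\chi$ is bounded in each degree. Let $T_p$ be its maximum on $U_{mp}\otimes\mathcal M$. In particular $T_0=0$.

**Lemma 7.** *Let $\lambda$ be the weight vector of $\mathcal X'_p$.*

(a) *We have $\min\lambda_j=0$ and $\max\lambda_j=\operatorname{osc}(\mathcal X'_p)=T_p$.*

(b) *We have $T_{p+p'}\ge T_p+T_{p'}$ and $T_p\le C_0mpT$. If $B$ spans, then $T_p\ge pT$.*

(c) *For $0\le i\le p$, at least $N_{mi}$ weights are $\le T_i$, and at least $N_{mi}$ weights are $\ge T_{p-i}$. Consequently*
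$$\|\lambda-\bar\lambda\|_1\ge\frac{N_{mi}}{N_{mp}}\,(T_{p-i}-T_i).\tag{18}$$

*Proof.* Write $\Lambda'_p$ as in (1). For $s=\sum c_j(t)e_j(t)$ we have
$$\chi(s)=\min_j(\operatorname{ord}_tc_j+\lambda_j)-\min_j\operatorname{ord}_tc_j.\tag{19}$$
So on the $\mathcal M$-span of any subset of the $e_j$, the function $\chi$ lies between the smallest and largest of the corresponding weights. Together with $\chi(e_j)=\lambda_j$, $\chi\ge0$ and $\chi(s_0^p)=0$, this proves (a).

The first two claims in (b) follow from the additivity of $\chi$ and Lemma 6. If $B$ spans, no element of $\Lambda\setminus t\Lambda$ vanishes on $B$. Then $\Lambda'_1=\Lambda$, so $T_1=T$ and $T_p\ge pT$.

For (c), note that $\chi\le T_i$ on the $N_{mi}$-dimensional space $s_0^{p-i}\cdot(U_{mi}\otimes\mathcal M)$. This space therefore meets the span of $\{e_j:\lambda_j>T_i\}$ trivially, which gives the first count.

Next choose $s_1\in U_{m(p-i)}\otimes\mathcal M$ with $\chi(s_1)=T_{p-i}$. On $s_1\cdot(U_{mi}\otimes\mathcal M)$ we have $\chi\ge T_{p-i}$. This space meets the span of $\{e_j:\lambda_j<T_{p-i}\}$ trivially, which gives the second count.

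If $T_{p-i}>T_i$, the two sets of weights are disjoint, and pairing them gives (18). Otherwise (18) is trivial. ∎

**Proof of Theorem B(1).** By Lemma 7(b), $T_p/p$ converges to $\sup_pT_p/p<\infty$. If the limit is $0$, all weights vanish and (3) is trivial.

Otherwise take $i=\lfloor p/4\rfloor$ in (18). Then $N_{mi}/N_{mp}\to4^{-n}$ and $(T_{p-i}-T_i)/T_p\to\frac12$. So $\|\lambda-\bar\lambda\|_1\ge4^{-n-1}T_p$ for large $p$. Theorem A with $r=1$ gives (3) with $K=4^{-n-1}\delta$. ∎

**Proof of Theorem B(2).** Take $i=\lfloor p/(2+2C_0m)\rfloor$. By Lemma 7(b),
$$T_{p-i}-T_i\ge(p-i-C_0mi)\,T\ge\tfrac12pT\ge\frac{T_p}{2C_0m}.$$
For all $p\ge1$, the ratio $N_{mi}/N_{mp}$ is bounded below by a positive constant depending only on $(X,L,m)$. Apply (18) and Theorem A. ∎

## 7. Bi-asymptotic stability and b-stability

### Proof of Theorem B(3)

We use the blow-up method of Stoppa [St] and Donaldson [D4], and organize the weights by leading exponents as in [Sz1]. Lemmas 1, 6 and 7 make the argument uniform.

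If $n=1$, Chow stability excludes $\mathbb P^1$, and every other curve satisfies (H). So assume $n\ge2$. Below, $c$ and $C$ are positive constants depending only on $(X,L,m)$.

Let $\gamma$ be a large multiple of $m$, let $j\ge j_0(\gamma)$, and put $k=mp=\gamma j$. Let $\mathcal X^0$ be the test configuration attached to $\mathcal X'_p$ by Lemma 1. It suffices to bound $\operatorname{Ch}(\mathcal X^0)$ from below.

*The filtration near $x$.* For $l=1$ and for large $l$, let $\chi_l(s)$ be the weight of $s\in U_{kl}$ in the filtration of (F1). By (19) and Lemma 6,
$$0\le\chi_1(s)\le T\operatorname{ord}_xs.$$

Give each nonzero section its leading exponent $\alpha\in\mathbb N^n$ at $x$, namely the lowest exponent of its Taylor series in the graded lexicographic order. For each exponent that occurs, let $c_l(\alpha)\ge0$ be the maximum of $\chi_l$ over sections with leading exponent $\alpha$.

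The dimension of a subspace equals the number of its leading exponents. Hence the $c_l(\alpha)$ are the weights of the filtration on $U_{kl}$. Those with $|\alpha|\ge jl$ are the weights of its restriction to $H^0(L^{kl}\otimes\mathfrak m_x^{jl})$. Put
$$W=\sum_\alpha c_1(\alpha),\qquad q_l=\sum_{|\alpha|<jl}c_l(\alpha).$$

Since $L^m$ is very ample and $p\ge j$, every $\alpha$ with $|\alpha|<j$ occurs for $l=1$. For these exponents $c_1(\alpha)\le Tj$. Using also Lemma 7 with $i=\lfloor p/2\rfloor$, we get
$$0\le q_1\le CTj^{n+1},\qquad W\ge c\,k^npT.\tag{20}$$

*A lattice point estimate.* We claim that
$$\liminf_{l\to\infty}l^{-n-1}q_l\ge q_1-CTj^n.\tag{21}$$
Multiplying sections gives $c_l(\alpha^1+\dots+\alpha^l)\ge\sum_hc_1(\alpha^h)$.

Consider a cube $\beta+[0,1]^n$ with $\beta\in\mathbb N^n$ and $|\beta|+n<j$. Each $\alpha\in l\beta+\{0,\dots,l-1\}^n$ is a sum of $l$ vertices of this cube: for each coordinate $a$, choose which $\alpha_a-l\beta_a$ summands have that coordinate equal to $\beta_a+1$. Average over all such choices. This shows that $c_l(\alpha)/l$ is at least the value at $\alpha/l$ of the multilinear interpolation of $c_1$ on the cube.

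Passing to Riemann sums, the cube contributes at least the mean of its vertex values to the left side of (21). All but $O(j^{n-1})$ of the points with $|\alpha|<j$ are vertices of $2^n$ such cubes. Each remaining point has $c_1\le Tj$. This proves (21).

*Comparison with the blow-up.* Put
$$a=Vk^n,\qquad\hat a=a-\frac{j^n}{n!},\qquad N=N_k,\qquad\hat N=N-\binom{j+n-1}{n}.$$
The restriction of $\chi_1$ to $H^0(L^k\otimes\mathfrak m_x^j)$ defines a test configuration of the blow-up. Let $\hat E$ be its invariant $E$. Chow stability of the blow-up gives
$$\hat E\ge(W-q_1)/\hat N.$$

The filtration that this test configuration generates in degree $l$ is contained in the restriction of the filtration $\chi_l$. So (F1) and (21) give $aE(\mathcal X^0)\ge\hat a\hat E+q_1-CTj^n$. Hence
$$a\operatorname{Ch}(\mathcal X^0)\ge W\Big(\frac{\hat a}{\hat N}-\frac aN\Big)+q_1\Big(1-\frac{\hat a}{\hat N}\Big)-CTj^n.\tag{22}$$

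Let $J=\binom{j+n-1}{n}-j^n/n!$. Since $n\ge2$, we have $cj^{n-1}\le J\le Cj^{n-1}$. Also $|N-a|\le Ck^{n-1}$. Thus
$$\hat aN-a\hat N=aJ-(N-a)\frac{j^n}{n!}\ge k^nj^{n-1}\Big(c-\frac C\gamma\Big),\qquad|\hat N-\hat a|\le Ck^{n-1}.$$
For large $\gamma$, the first bracket in (22) is therefore at least $cj^{n-1}k^{-n}$, and the second has absolute value at most $C/k$. By (20),
$$a\operatorname{Ch}(\mathcal X^0)\ge Tj^n\,(c\gamma/m-C).$$

Fix $\gamma$, depending only on $(X,L,m)$, so large that $c\gamma/m-C\ge1$. For all $p=\gamma j/m$ with $j\ge j_0(\gamma)$, Lemmas 1 and 7 then give
$$\operatorname{Ch}(\mathcal X'_p)\ge\frac{T}{V\gamma^n}\ge\frac{1}{C_0V\gamma^n}\cdot\frac{\operatorname{osc}(\mathcal X'_p)}{mp}.\qquad∎$$

### Proof of Theorem B(4)

We recall what is needed from [D3, §§2.1, 2.2, 3.2]. For a limit scheme $W$, the invariant $\Psi(W)$ is a supremum over the arcs in $SL_N$ with central fibre $W$. The quantity maximized is the pole order of the Chow form divided by $\max|\lambda_i|$.

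A *web of descendants* at multiplicity $m$ is a sequence of schemes $(W'_p)$ with, among others, the following properties.

* $W'_1$ is a nontrivial limit of exponent $m$, with a distinguished generically reduced component $B$ that spans.
* Each $W'_p$ is the central fibre of $\mathcal X'_p$ for some degeneration $\mathcal X$ with central fibre $W'_1$. The degeneration $\mathcal X$ may depend on $p$.

The pair $(X,L)$ is *b-stable* if, for all large $m$, every web satisfies $\limsup_pp^{1-n}\Psi(W'_p)>0$.

Fix a web and an integer $p$, and let $\mathcal X$ be as above. Since $\mathcal X$ is nontrivial and $B$ spans, Lemma 7 gives $\operatorname{osc}(\mathcal X'_p)\ge pT>0$. A base change and a scalar factor put the arc of $\mathcal X'_p$ in $SL_N$ without changing its central fibre. Since $\max|\lambda_i-\bar\lambda|\le\operatorname{osc}(\mathcal X'_p)$, whenever (3) holds we get
$$\Psi(W'_p)\ge(n+1)(mp)^nL^n\,\frac{\operatorname{Ch}(\mathcal X'_p)}{\operatorname{osc}(\mathcal X'_p)}\ge(n+1)L^nK\,(mp)^{n-1}.$$

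By part 2 or part 3, this holds for infinitely many $p$, and neither $K$ nor the set of such $p$ depends on $\mathcal X$. Hence $(X,L)$ is b-stable. Under (H), part 2 shows that even $\liminf_pp^{1-n}\Psi(W'_p)$ has a positive lower bound independent of the web. ∎
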